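\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\df}{def}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Minimal disks bounded by a polygon]
{Every polygon in Euclidean space bounds finitely many minimal disks}
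\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple closed polygon in Euclidean three-space bounds
only finitely many minimal disks. Nothing else is assumed about the
polygon, and the disks may be unstable or branched. This settles a
problem of Nitsche. The proof shows that the periods of the conjugate
surface cannot vary along a family of solutions. Its main tool is a
theorem of the fixed part for the Hodge structures carried by unitary
solutions of the Schlesinger equations.
\end{abstract}

\subjclass{Primary: 53A10. Secondary: 49Q05, 34M56, 32G20, 03C64}
\keywords{Minimal surfaces, Plateau problem, polygons, Fuchsian systems,
isomonodromy, variations of Hodge structure}

\maketitle

\section{Introduction}

The subject of this paper is the number of minimal disks in $\R^3$ whose
boundary is made of pieces of straight lines. It has been known since
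Riemann that the Weierstrass data of such a disk solve a Fuchsian
equation, whose monodromy is given by the directions of the lines. For
three complete lines in generic position and helicoidal ends with given
parameters, Daniel \cite{daniel} deduced from this equation that there
are at most four disks. His count is algebraic, because three points on
the boundary of a disk have no moduli. For a polygon with four or more
vertices, the preimages of the vertices are unknown and satisfy
transcendental equations. Garnier \cite{garnier} and Desideri
\cite{desideri} studied these equations by isomonodromic deformations,
with a view to existence.

In 1978 Nitsche conjectured that a reasonably well behaved contour, and
in particular a simple closed polygon, bounds only finitely many minimal
disks (see \cite{jakob}). Finiteness is known for the disks of least area
bounded by an analytic curve \cite{tomi}, and for generic smooth curves
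\cite{bohme}. For polygons, Heinz \cite{heinz} proved that the solutions
are critical points of an analytic function of finitely many variables,
introduced by Marx and Shiffman. The problem is then to exclude curves of
critical points. Jakob \cite{jakob} proved that an extreme polygon bounds
finitely many immersed stable disks. His argument, like Tomi's, uses a
Jacobi field of constant sign, and so does not apply to unstable disks.

We solve the problem in general: {\it every simple closed polygon in
$\R^3$ bounds only finitely many minimal disks} (theorem \ref{finite}).

The method is as follows. The differential of a minimal disk extends to
a multivalued holomorphic form on the sphere. The polygon prescribes the
real parts of its periods. We first show that the imaginary parts are
also constant along any curve of critical points (proposition
\ref{constantperiods}). Since the sphere has no holomorphic $1$-form, the
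variation is then tangent to the surface, and finiteness follows.

To control the periods we adapt the differential proof of the
Ax--Schanuel theorem given by Bl\'azquez-Sanz, Casale, Freitag and Nagloo
\cite{bcfn}. This requires an analogue of the theorem of the fixed part
of Griffiths and Schmid \cite{schmid}. The classical theorem does not
apply, because the relevant solutions of the Schlesinger equations are
transcendental (an Ax--Schanuel theorem for the Riemann--Hilbert
correspondence in rank one is given in \cite{pila}). We prove the analogue
in theorem \ref{fixedpart}. As in the work of Forni \cite{forni} and Filip
\cite{filip} on Teichm\"uller disks, we use that Hodge norms of flat
tensors are subharmonic. Unlike them, we have no finite invariant
measure. We use instead the Hodge volume transverse to the leaves, and
most of section \ref{sectionfixed} is spent bounding it where the poles
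collide.

\section{Preliminaries}

Let $n\geqslant4$. We denote by $M$ the space of $n$-tuples $t$ of
distinct points of $\bar\C$ with $t_1=0$, $t_2=1$, $t_n=\infty$, and by
$\bar M$ its compactification by stable curves. A marking of $t$
identifies the fundamental group of $\bar\C\setminus\{t_1,\dots,t_n\}$
with a fixed group $\pi$. The scalar product of $\R^3$ is extended
bilinearly to $\C^3$ and denoted by a dot. The letters $c$ and $C$ denote
positive constants, and $a\lesssim b$ means $a\leqslant Cb$.

We use the standard properties of sets definable in the o-minimal
structure $\R_{\rm an,exp}$ \cite{dries}: cell decomposition, definable
choice, and the following consequence of Crofton's formula. In a definable
family of sets of dimension at most $d$, the part of a set lying in a ball
of radius $R$ has $d$-dimensional volume $\rmO(R^d)$, uniformly.

\subsection{Periods}

Let $\rho:\pi\to\mathrm{SU}_2$ be irreducible, with noncentral monodromy
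at each puncture. It acts on $\mathfrak{su}_2=\R^3$. Let $H$ be the space
of classes in $H^1(\pi,\R^3)$ that vanish on the loops around the
punctures. It has dimension $N=2n-6$, and the cup product is a symplectic
form $\Omega$ on it.

Given a marked $t$, each class has a unique square integrable harmonic
representative \cite{zucker,timmerscheidt}. This defines the Hodge norm
$\|\cdot\|$, the star operator $\star$, with
$\Omega(v,v')=\pm\langle\star v,v'\rangle$, and a decomposition
$H_\C=H^{1,0}\oplus H^{0,1}$. The elements of $H^{1,0}$ are the classes of
the $\rho$-equivariant, square integrable, holomorphic $\C^3$-valued
$1$-forms $\varphi$. We simply call these {\it holomorphic forms}. In a
local coordinate $z$ centred at a puncture, $\varphi$ is a sum of terms
$z^{b-1}f(z)\rmd z$ with $b>0$ and $f$ holomorphic. We say that $\varphi$
is {\it null} if $\varphi\cdot\varphi=0$.

When $t$ varies and $\rho$ is fixed, $H^{1,0}$ varies holomorphically, and
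the trivial connection of $H_\C$ splits as
$$\nabla=D+\theta+\theta^*.$$
Here $D$ preserves the norm and the decomposition, $\theta$ is a
$(1,0)$-form with values in $\mathrm{Hom}(H^{1,0},H^{0,1})$, $\theta^*$ is
its adjoint, and $D''\theta=0$. A {\it tensor bundle} is a bundle associated
to $H_\C$ by a subrepresentation of a finite sum of tensor powers of $\C^N$
and its dual. It has the same structure; it is graded by Hodge type, and
$\theta$ lowers the grading by one.

\begin{lemma} \label{isotropy}
Let $\varphi$ be a holomorphic family of null holomorphic forms, with
$\rho$ fixed. Then $\Omega(\nabla_\xi[\varphi],\nabla_{\xi'}[\varphi])=0$
for all tangent vectors $\xi$, $\xi'$ at a point of the base.
\end{lemma}

\begin{proof}
Identify the punctured spheres by diffeomorphisms that are translations
near the punctures. A derivative $\dot\varphi$ of the family is closed and
square integrable, and its $(0,1)$-part is the product of $\varphi$ by a
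Beltrami differential. Since $\varphi\cdot\varphi=0$, the $1$-form
$\Omega([\varphi],\nabla[\varphi])$ vanishes on the base. So does its
exterior derivative.
\end{proof}

\subsection{Fuchsian systems} \label{fuchs}

Fix real numbers $a_1,\dots,a_n$ with $2a_j\notin\Z$. Let $\cF$ be the
smooth algebraic variety of the systems
$$Y'=\sum_{j<n}\frac{A_j}{z-t_j}\,Y,\qquad t\in M,$$
with irreducible monodromy, where $A_j$ has eigenvalues $\pm a_j$ for all
$j\leqslant n$ and $A_n=-\sum_{j<n}A_j$. Let $\cB$ be the complex manifold
of conjugacy classes of irreducible representations in $\mathrm{SL}_2(\C)$
with the corresponding local monodromies. The unitary classes form a real
form $U$ of $\cB$, and $T_\rho U=H$. A system is {\it unitary} if its
monodromy is in $U$. We recall the following facts \cite{anosov,iwasaki}.

Once a marking is chosen, the monodromy is a local holomorphic submersion
from $\cF$ to $\cB$. Its fibres are given by conjugation and the
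Schlesinger equations, so they form an algebraic foliation. The normal
bundle of this foliation is an algebraic vector bundle, with an algebraic
flat connection along the leaves. On a unitary leaf it is $(H_\C,\nabla)$,
and we keep this notation on all of $\cF$. By Plemelj's theorem, any pair
$(t,\rho)$ as above comes from such a system for suitable $a_j$, after
changing the signs of the local monodromies. The signs do not affect $H$.

A holomorphic form $\varphi$ corresponds to the rational form
$\Psi=Y\varphi Y^{-1}$, whose poles have bounded order. Square
integrability is a finite set of linear conditions on the Laurent
coefficients of $\Psi$, and these conditions are algebraic on $\cF$.
Since $2a_j\notin\Z$, subtracting from $\Psi$ the covariant derivative of a
rational matrix, found by linear algebra, leaves simple poles with residues
in $[\mathfrak{sl}_2,A_j]$. This is a tangent vector to $\cF$, and its image
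in the normal bundle is $[\varphi]$. Thus the class $[\Psi]=[\varphi]$ is an
algebraic function of $(t,A,\Psi)$. In particular $H^{1,0}$ and $\theta$ are
continuous on the set of unitary systems.

\subsection{Three lemmas}

For a $(1,0)$-form $b$ on a K\"ahler manifold, $\dv b$ is the trace of
$\bar\partial b$.

\begin{lemma} \label{bochner}
Consider a K\"ahler manifold mapped holomorphically to $M$, with $\rho$
fixed. Let $\tau$ be a nowhere zero section of a tensor bundle, with
$\|\nabla\tau\|\leqslant\nu\|\tau\|$. Set
$$b_\tau=\frac{\langle\theta\tau,\tau\rangle}{\|\tau\|^2},\qquad
K_\tau=\frac{\|\theta\tau\|^2+\|\theta^*\tau\|^2}{\|\tau\|^2}.$$
Then, with constants depending only on the representation and the
dimension,
$$\partial\log\|\tau\|=-b_\tau+\rmO(\nu),\qquad |b_\tau|^2\leqslant K_\tau,
\qquad-\re\dv b_\tau\geqslant cK_\tau-C\nu|\theta|.$$
\end{lemma}

\begin{proof}
We have $D\tau=-\theta\tau-\theta^*\tau+\rmO(\nu\|\tau\|)$. This gives the
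first formula and, with $D''\theta=0$,
$$-\dv b_\tau=K_\tau-2|b_\tau|^2+\rmO(\nu|\theta|).$$
It remains to prove $2|b_\tau|^2\leqslant(1-c)K_\tau$, which we do in each
direction. Let $\|\tau\|=1$, let $\tau_p$ be the graded components, and set
$w_p=\|\tau_p\|^2$ and $b_p=\langle\theta\tau_p,\tau_{p-1}\rangle$. Then
$K_\tau\geqslant\sum|b_p|^2(w_p^{-1}+w_{p-1}^{-1})$, omitting the terms where
$w_pw_{p-1}=0$. Hence
$$|b_\tau|^2\leqslant K_\tau\sum_p\frac{w_pw_{p-1}}{w_p+w_{p-1}}.$$
Each term is at most $(w_p+w_{p-1})/4$, with equality only if $w_p=w_{p-1}$.
As there are finitely many degrees, the sum is less than $1/2$ on the
compact simplex $\sum w_p=1$.
\end{proof}

\begin{lemma} \label{almostcomplex}
Let $\cT\subset H$ be a subspace with a second Euclidean norm $|\cdot|_0$.
Assume that, for $v,v'\in\cT$,
$$\dist(\star v,\cT)\leqslant C|v|_0,\qquad
|\Omega(v,v')|\leqslant C|v|_0|v'|_0,$$
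where the distance is for the Hodge norm. Then the Hodge volume of $\cT$ is
at most $C'$ times its volume for $|\cdot|_0$, where $C'$ depends only on $C$
and $N$.
\end{lemma}

\begin{proof}
Take a basis $(v_i)$, orthonormal for $|\cdot|_0$ and orthogonal for the
Hodge norm. Set $h_i=\|v_i\|$, $e_i=v_i/h_i$ and $I=\{i\,|\,h_i\geqslant K\}$,
with $K$ large. The orthonormal vectors $\star e_i$, $i\in I$, are within
$C/K$ of $\cT$. So some minor
$\det(\langle\star e_i,e_j\rangle)_{i\in I,j\in I'}$ has absolute value at
least $c$. Its entries are $\rmO(1/h_ih_j)$, so
$\prod_Ih_i\prod_{I'}h_j\lesssim1$. Since $h_j\geqslant1$ on $I\cap I'$ and
$h_j<K$ outside $I$, the product of all the $h_i$ is bounded.
\end{proof}

For the third lemma, fix $m\geqslant1$. Let $G_m$ be the group of $m$-jets of
diffeomorphisms of $(\R^N,0)$. Let $\mathrm{Gr}$ be the set of complex
subspaces $I$ of the space of complex polynomials on $\R^N$ of degree at most
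$m$ without constant term. Set $\tau_I=v\otimes\bar v$, where $v$ generates
the top exterior power of $I$. For a real arc
$\gamma(w)=\sum_{i=1}^m\gamma_iw^i$, let $\df(I,\gamma)$ be the norm of the
linear map $f\mapsto f\circ\gamma\bmod w^{m+1}$ on $I$. Let $V(I)\subset\R^N$
be the span of the vectors $\gamma_1$ of the arcs with $\df(I,\gamma)=0$.

\begin{lemma} \label{jets}
The set $\mathrm{Gr}$ is a finite union of $G_m$-invariant semialgebraic sets
$Z$ with the following property. There are $\varepsilon>0$ and a homogeneous
$G_m$-equivariant polynomial map $P$, of some degree $d$, whose target is a
tensor representation of $\mathrm{GL}_N(\R)\subset G_m$, such that
$$\Theta(I)=\|P(\tau_I)\|/\|\tau_I\|^d$$
is positive on $Z$, and
$$\dist(\gamma_1,V(I))\leqslant C\,\Theta(I)^{-C}\df(I,\gamma)^\varepsilon
\quad\text{for $I\in Z$ and $|\gamma_i|\leqslant1$.}$$
\end{lemma}

\begin{proof}
By the \L ojasiewicz inequality, whose exponent is uniform in a semialgebraic
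family \cite{dries}, we have
$\dist(\gamma_1,V(I))\leqslant\Lambda(I)\df(I,\gamma)^\varepsilon$. The best
constant $\Lambda$ is a finite semialgebraic function. Rescaling $w$ shows that
$\Lambda(gI)\lesssim\Lambda(I)$, locally uniformly in $g\in G_m$.

Start with a component $Z_0$ of $\mathrm{Gr}$. Let $Z_{i+1}$ be the real Zariski
closure of the set where $\Lambda|_{Z_i}$ is not locally bounded. It is invariant
and has smaller dimension than $Z_i$. Take $Z=Z_i\setminus Z_{i+1}$. For $d$
large, let $P(\tau)$ be the evaluation at $\tau$ on the space of homogeneous
polynomials of degree $d$ vanishing on $Z_{i+1}$. Then $\Lambda$ is bounded on the
compact set $Z_i\cap\{\Theta\geqslant c\}$. Its supremum is a semialgebraic
function of $c$, hence is $\rmO(c^{-C})$.
\end{proof}

\section{A theorem of the fixed part} \label{sectionfixed}

In this section $S$ is a smooth irreducible affine variety with a morphism to
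$\cF$, and the monodromy has constant rank on $S$. The {\it leaves} of $S$ are the
leaves of the foliation by the fibres of the monodromy. We assume that their
dimension $r$ is positive.

\begin{thm} \label{fixedpart}
Let $\cL$ be a holomorphic line subbundle of a tensor bundle over $S$, parallel
along the leaves. Then at every unitary point of $S$ we have
$\theta(\xi)\cL=\theta(\xi)^*\cL=0$ for all vectors $\xi$ tangent to the leaf.
\end{thm}

\subsection{The transverse measure}

Embed $S$ as a closed subvariety of $\C^q$, and set $L=1+\log(1+|\cdot|^2)$. The
leaves carry the K\"ahler form $\omega=\rmi\partial\bar\partial L$. From now on
$\partial$, $\nabla$ and $\dv$ are taken along the leaves.

Near a point, $S$ is the product of a piece of leaf and a complex submanifold
$T\subset\cB$. Let $\cS_k$ be the set of unitary points at which $T\cap U$ is a
real analytic manifold of dimension $k$, and let $\cT\subset H$ be its tangent
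space. Each $\cS_k$ is a union of leaves, and the union of the $\cS_k$ is dense in
the set of unitary points. We fix $k$.

Choose a Riemannian metric on $U$. Let $\rmd v$ be the volume it induces on
$T\cap U$, and $J$ the Hodge norm of a unit $k$-vector of $\cT$. The measure
$$\rmd\mu=J\,\rmd v\,\omega^r$$
on $\cS_k$ depends neither on the metric nor on the marking. Along a leaf, $J$ is
the norm of a flat tensor; we write $b_J$ for the form given by lemma
\ref{bochner}.

Let $\cS'\subset\cS_k$ be a Borel union of leaves. Let $G\geqslant0$ be a function
with bounded support and $b$ a $(1,0)$-form, both smooth along the leaves and
bounded with their derivatives on this support. A partition of unity on $S$ and an
integration by parts on each piece of leaf give
\begin{equation} \label{parts}
-\int_{\cS'}G\dv b\,\rmd\mu=\int_{\cS'}G\langle b,a\rangle\,\rmd\mu,
\qquad a=\partial\log(GJ).
\end{equation}

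\subsection{Comparison with a fixed metric}

We give $U$ the quotient $|\cdot|_U$ of the metric induced by $\mathrm{SU}_2^n$.
There are only finitely many reducible unitary classes with the given local
monodromies.

The space $M$ is the interior of a compact manifold with corners, the real blow-up
of $\bar M$ along its boundary. Cover this manifold by finitely many simply
connected open sets, each with a marking, so that only finitely many changes of
marking occur. Let $(\chi_\alpha)$ be a smooth subordinate partition of unity. At a
unitary point, set $\delta=\sum\chi_\alpha\delta_\alpha$, where $\delta_\alpha$ is
the distance from the monodromy in the marking $\alpha$ to the reducible
representations. The $\delta_\alpha$ are constant along the leaves and comparable
with one another.

Let $\lambda$ be the norm of $\rmd t$ along the leaves, for a smooth metric on the
logarithmic tangent bundle of $\bar M$. Then
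\begin{equation} \label{lambda}
|\rmd\chi_\alpha|\lesssim\lambda,\qquad|\partial\delta|\lesssim\delta\lambda,\qquad
|\theta|\lesssim\lambda.
\end{equation}
The last inequality is the Schwarz lemma for the period map to the Siegel space,
applied to disks of fixed size in logarithmic coordinates.

The cross-ratios are regular functions on $S$. Hence, away from its punctures, the
sphere is made of parts of bounded geometry joined by cylinders of length
$\rmO(L)$. A partition of unity turns a cocycle of norm $1$ into a closed form that
vanishes near the punctures and is bounded on these parts and cylinders. This proves
the first of the inequalities
\begin{equation} \label{comparison}
\|v\|\lesssim L^{1/2}|v|_U,\qquad|v|_U\lesssim\delta^{-C}L^{1/2}\|v\|.
\end{equation}
The second follows by duality with respect to $\Omega$, because a continuous
semialgebraic function on $U$ is $\rmO(\delta^{-C})$. For the same reason, the jets
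of fixed order of the exponential map, of the quotient map and of the changes of
marking are $\rmO(\delta^{-C})$.

Given $m$, let $\log^\alpha:(U,\rho)\to(H,0)$ be the $m$-jet of the inverse of the
exponential map in the marking $\alpha$. At a unitary point $s$, set
$$\log_s=\sum\chi_\alpha\log^\alpha.$$
This is the jet of a chart tangent to the identity. Its derivative along a leaf is a
vector field on $H$ that vanishes to second order at $0$. By (\ref{lambda}) and
(\ref{comparison}), its Hodge norm is $\rmO((L/\delta)^C\lambda)$.

\subsection{Coordinates near the boundary}

Fix a stable curve. A nearby point of $M$ is obtained by moving the special points
of its components slightly and making an identification $\zeta_e^+\zeta_e^-=x_e$ at
each node $e$. The {\it neck} $|x_e|\leqslant|\zeta_e^+|\leqslant1$ is a cylinder of
length $L_e=-\log|x_e|\geqslant1$. The rest is the {\it thick part}.

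Let $h=\mathrm{diag}(1,-1)$. A {\it datum} $u$ consists of numbers $\sigma_e$, a
representation in $\mathrm{SL}_2(\C)$ for each component, and frames at the special
points. In these frames the flat bundles must have the form
$\rmd-a_jh\,\rmd z/z$ at the $j$-th puncture and
$\rmd\pm\sigma_eh\,\rmd\zeta_e^\pm/\zeta_e^\pm$ at the node $e$. The data form an
analytic set. A datum is {\it unitary} if its representations and frames are unitary
and $\sigma_e\in[0,1/2]$. The unitary data form a compact set.

Given $y_e\in\C^*$, we glue sections on the neck by $f^-=y_e^hf^+$. The parallel
transport across the neck is then $\exp(\rmi\vartheta_eh)$, where
\begin{equation} \label{twist}
\rmi\vartheta_e=\log y_e-\sigma_e\log x_e.
\end{equation}
The monodromy of the glued bundle is a holomorphic function $\rho(u,\vartheta)$. It
is unitary when $u$ is unitary and $\vartheta$ is real. Every unitary representation
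is obtained in this way, and then $|y_e|\leqslant1$ and $z_e=x_e/y_e$ satisfies
$|z_e|\leqslant|x_e|^{1/2}$. These are the parameters of Jimbo's asymptotics
\cite{jimbo}.

\begin{lemma} \label{charts}
There are finitely many holomorphic maps $\Pi$ to $S$, each defined on a polydisk
$\{|s_i|<2\}$ minus some coordinate hyperplanes, with the following properties.
\begin{enumerate}
\item[1.] The system $\Pi(s)$ is obtained by gluing, and $u$, $x_e$, $y_e$ and the
moduli of the components are holomorphic on the whole polydisk.
\item[2.] Up to nonvanishing holomorphic factors, $x_e=\prod s_i^{p_{ei}}$ and
$y_e=\prod s_i^{q_{ei}}$, with $0\leqslant q_{ei}\leqslant p_{ei}$. The form
$\Pi^*\omega$ is smooth on the polydisk. With $l_i=-\log|s_i|$, the function $L$ is
the sum of a smooth function and a nonnegative combination of the $l_i$.
\item[3.] Every unitary point of $S$ is some $\Pi(s)$ with $|s_i|\leqslant1$, $u(s)$
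unitary and $\vartheta(s)$ real.
\end{enumerate}
\end{lemma}

\begin{proof}
Take as parameters $u$, the moduli of the components and the pairs $(y_e,z_e)$, with
$z_e$ small. The curves $\zeta_e^+\zeta_e^-=y_ez_e$ form a proper family. The glued
bundle extends to it as a coherent sheaf: near a node we take the direct sum of the
ideals $(y_e,\zeta_e^-)$ and $(y_e,\zeta_e^+)$, as in \cite{faltings}. Indeed, the
first is generated by $y_e$ where $\zeta_e^+\neq0$ and by $1$ where
$\zeta_e^-\neq0$, and conversely for the second.

By Grauert's theorem the direct image of this sheaf is coherent. By compactness,
finitely many neighbourhoods $B$ of the parameter space, on which the direct image
has finitely many generators, contain parameters for all unitary systems. At such a
parameter the glued bundle is trivial, because a logarithmic connection is determined
by its monodromy and its nonresonant exponents. Its $H^1$ then vanishes, so two of the
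generators form a frame of it. In this frame the connection is a Fuchsian system
with residues $E_j^{-1}a_jhE_j$. Here $E_j$ is the matrix of the two sections at the
$j$-th puncture, which is holomorphic on $B$.

For each $B$ and each pair of generators, consider the triples $(b,g,w)$ in
$B\times\mathrm{PGL}_2(\C)\times S$ such that $y_ez_e\det E_j\neq0$ at $b$ and $g$
conjugates the system of $b$ to that of $w$. They form the complement of a
hypersurface in an analytic subset of $B\times\mathbb P^3\times\mathbb P^q$. Resolve
this subset so that the hypersurface becomes a divisor with normal crossings. The
resolution is proper and surjective. After shrinking $B$, finitely many of its
coordinate polydisks give the maps $\Pi$.
\end{proof}

Let $I_0$ be the set of the $i$ such that some $p_{ei}$ is positive. For $i\in I_0$
we have $l_i\lesssim L$. The set of points $s$ described in property 3 is definable.
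Choose definably one such preimage of each unitary point. Then cut the result into
finitely many cells, on which $\Pi$ is an embedding and the arguments of the deleted
coordinates are continuous and bounded. We call the cells of dimension $k+2r$
{\it pieces}. They cover $\cS_k$ up to a set of measure zero, and they are open in
$\cS_k$ where they meet it. On a piece $\vartheta$ is bounded, and the monodromy is
a definable map in one of finitely many markings.

\begin{lemma} \label{rough}
For $R\geqslant2$ and $\delta_0>0$ we have
$$\int_{\cS_k\cap\{L\leqslant2R^2,\ \delta\leqslant\delta_0\}}
(1+\lambda^2+|\partial L|^2)\,\rmd\mu\lesssim R^C\delta_0.$$
\end{lemma}

\begin{proof}
We work on a piece. By (\ref{comparison}), $J\lesssim R^k$ for the metric
$|\cdot|_U$. On a fibre of the monodromy, $(1+\lambda^2+|\partial L|^2)\omega^r$ is
bounded by the volume in the coordinates $s_i$ and $\log s_i$. Only those logarithms
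are needed that have $i\in I_0$ or occur in $L$, and these are $\rmO(R^2)$. So the
integral over a fibre is $\rmO(R^C)$.

The image of the piece in $U$ is definable, of dimension $k$ at the points we
consider. Lift it semialgebraically to representations lying within $\rmO(\delta)$ of
a finite set of diagonal ones. The part where $\delta\leqslant\delta_0$ then has volume
$\rmO(\delta_0^k)$. If $k=0$ it is finite, and so it is empty for small $\delta_0$.
\end{proof}

\subsection{The weight}

The bound of lemma \ref{rough} is too weak for our purpose. We improve it outside a
set that a weight will make negligible.

Let $s\in\cS_k$, and let $I$ be the space of $m$-jets at $\rho$ of holomorphic
functions vanishing on $T$. For $m$ large we have $V(I)=\cT$. Indeed, arcs in $T\cap U$
give $\cT\subset V(I)$. Conversely, a real arc with $\df(I,\gamma)=0$ is at distance
$\rmO(w^{m+1})$ from $T$. By the \L ojasiewicz inequality it is at distance
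$\mathrm o(w)$ from $T\cap U$ if $m$ is large.

Hence $\cS_k$ is a countable union of Borel unions of leaves $\cS'$, on each of which
$m$ is fixed, $V(I)=\cT$, and $I$ lies in one set $Z$ of lemma \ref{jets}. These
conditions do not depend on the chart of $U$. We fix one $\cS'$.

Let $R$ be a large parameter, and let $M_1$ and $M_2$ be constants to be chosen. Set
$$\cD=\cS'\cap\{L\leqslant2R^2,\ \delta\geqslant R^{-M_1}\},\qquad\kappa=R^{-M_2}.$$
We read $I$ in the chart $\kappa^{-1}\log_s$, with the Hodge norm on $H$. This gives
sections $\tau=\tau_I$ and $\tau'=P(\tau_I)$ of two tensor bundles, and the bounded
positive function $\Theta=\|\tau'\|/\|\tau\|^d$ on $\cS'$.

Locally along a leaf we take for $\tau$ the image of a fixed generator. Then
$\nabla\tau$ and $\nabla\tau'$ are obtained by applying to $\tau$ and $\tau'$ the
derivative of the chart. This vector field vanishes to second order, so the dilation
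multiplies it by $\rmO(\kappa)$. Therefore lemma \ref{bochner} applies to $\tau$ and
$\tau'$, with
\begin{equation} \label{nu}
\nu=C\kappa(L/\delta)^C\lambda.
\end{equation}
If $\Theta_1$ denotes the function obtained with $\kappa=1$, then
\begin{equation} \label{lower}
\Theta\geqslant\kappa^{c_0}\Theta_1,
\end{equation}
where $c_0$ depends only on $m$ and $Z$.

\begin{lemma} \label{fine}
For every $M_3$ we have
$\mu(\cD\cap\{\Theta\geqslant R^{-M_3}\})\lesssim(\log R)^C$. The constants may depend
on $M_1$, $M_2$ and $M_3$.
\end{lemma}

\begin{proof}
We work at a point $s$ of a piece that lies in this set. For a real vector $b=(b_e)$,
let $\tw(b)\in H$ be the derivative of $\rho(u,\vartheta+wb)$ at $w=0$. For $i\in I_0$,
set $\beta_i=(q_{ei}-\sigma_ep_{ei})_e$.

We first show that $\tw(\beta_i)$ is close to $\cT$ when $s_i$ is small. Assume that
$L|s_i|\leqslant1$, and replace $s_i$ by $e^{\rmi w}s_i$ with $w\in\C$,
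$|w|\leqslant1/2$. Then $u$ changes by $\rmO(|s_i|)$, and by (\ref{twist}) $\vartheta$
changes by $w\beta_i+\rmO(L|s_i|)$. The monodromy describes a holomorphic arc, whose
germ lies in $T$. By Cauchy's estimates, its $m$-jet differs by $\rmO(L|s_i|)$ from that
of the arc $\rho(u,\vartheta+w\beta_i)$, which lies in $U$ for real $w$. In the chart
$\kappa^{-1}\log_s$ both jets are $\rmO(R^C)$, and they differ by $\rmO(R^C|s_i|)$.
Rescaling $w$ by a power of $R$ and applying lemma \ref{jets}, we get
\begin{equation} \label{near}
\dist(\tw(\beta_i),\cT)\lesssim\phi'(l_i),\qquad
\phi(l)=\int_0^l\min(1,R^Ce^{-\varepsilon l'})\,\rmd l'.
\end{equation}
This also holds when $L|s_i|>1$, since $\|\tw(b)\|\lesssim|b|$, as we now see.

Write $\zeta_e^+=e^{-\varrho+\rmi\alpha}$ on the neck $e$. In a unitary trivialization
the connection there is
$$\rmd+\rmi h\Big(\sigma_e\,\rmd\alpha-
(\vartheta_e+\sigma_e\arg x_e)\frac{\rmd\varrho}{L_e}\Big).$$
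So, up to sign, $\tw(b)$ is represented by the form equal to
$\rmi hb_e\,\rmd\varrho/L_e$ on the necks and to $0$ elsewhere.

Consider a tangent vector to the piece, denoted by a dot, and let $v\in\cT$ be the
corresponding variation of the monodromy. Vary the connection while keeping the marked
surface fixed. This represents $v$ by a closed form that vanishes near the punctures, is
$\rmO(|\dot s|)$ on the thick part, and equals
$$\rmi h\dot\sigma_e\,\rmd\alpha+\rmO(|\dot s|+|\dot\vartheta|)\,
\rmi h\,\rmd\varrho/L_e$$
on the necks. It follows that $\Omega$ is bounded in terms of
$|\dot s|+|\dot\vartheta|$. Since $\star$ commutes with the projection onto harmonic forms,
it also follows that
$$\star v=\pm\tw\big((L_e\dot\sigma_e)_e\big)+\rmO(|\dot s|+|\dot\vartheta|).$$
Now $\vartheta$ is real on the piece, that is, $\log|y_e|=-\sigma_eL_e$. Differentiating,
we find $(L_e\dot\sigma_e)_e=\sum_{i\in I_0}\dot l_i\beta_i+\rmO(|\dot s|)$. With
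(\ref{near}) we obtain
$$\dist(\star v,\cT)\lesssim|\dot s|+|\dot\vartheta|+
\sum_{i\in I_0}\phi'(l_i)|\dot l_i|.$$

Give the piece the metric induced by the map $(s,\vartheta,(\phi(l_i))_{i\in I_0})$, and
give $\cT$ the quotient norm. By lemma \ref{almostcomplex}, the Hodge volume of $\cT$ is
bounded by its volume for this norm. The form $\omega$ is bounded by the same metric. So
$\rmd\mu$ is bounded by the volume element of the metric. The map is definable, with
parameter $R$, and it is $\rmO(\log R)$. Hence the piece has volume $\rmO((\log R)^C)$.
\end{proof}

\subsection{Proof of theorem \ref{fixedpart}}

Let $K_\cL$ be the function of lemma \ref{bochner} for a local flat section of $\cL$. It is
continuous on the set of unitary points. So it suffices to prove that it vanishes almost
everywhere on each $\cS'$. All integrals below are over $\cS'$, with respect to $\mu$.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to
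$0$ on $[2,\infty)$. For a small $\eta>0$, set
$$\psi=\chi(L/R^2)\big(1-\chi(R^{M_1}\delta)\big),\qquad G=e^{-L/R}\,\Theta^\eta\,\psi^2.$$
By lemma \ref{rough}, (\ref{lambda}) and (\ref{nu}), we can choose first $M_1$ and then $M_2$
so that
\begin{equation} \label{errors}
\int e^{-L/R}|\partial\psi|^2+\int_\cD(\nu^2+\nu|\theta|)\lesssim\frac1R.
\end{equation}
Let $a=\partial\log(GJ)$. Apply (\ref{parts}) and lemma \ref{bochner} to $\tau$, to $\tau'$
and to $\cL$. If $K$ is any of the three corresponding functions, we get
$c\int GK\leqslant\int G\sqrt K|a|+\rmO(1/R)$, and so
\begin{equation} \label{absorb}
\int GK\lesssim\int G|a|^2+\frac1R.
\end{equation}
On the other hand,
$$a=-b_J-\frac{\partial L}R+\eta(d\,b_\tau-b_{\tau'})+2\frac{\partial\psi}\psi+\rmO(\nu).$$
Take the scalar product with $Ga$ and integrate. By (\ref{parts}), the first term contributes
$\re\int G\dv b_J$, which is nonpositive by lemma \ref{bochner}. The second contributes
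$\rmO(R^{-1}\int G)$, since $\dv\partial L$ is constant. By the Cauchy--Schwarz inequality and
(\ref{errors}), we conclude that
$$\int G|a|^2\lesssim\frac1R\int G+\eta^2\int G(K_\tau+K_{\tau'})+\frac1R.$$
The constants here and in (\ref{absorb}) do not depend on $R$ or on $\eta\leqslant1$. Fix $\eta$
so small that the middle term is absorbed by (\ref{absorb}), and that
$\eta c_0M_2\leqslant1/2$. Then
$$\int GK_\cL\lesssim\frac1R\Big(1+\int G\Big).$$

By lemma \ref{rough}, the set where $\Theta\leqslant R^{-M_3}$ contributes
$\rmO(R^{C-\eta M_3})$ to $\int G$. This is bounded if $M_3$ is large. By lemma \ref{fine}, the
rest contributes $\rmO((\log R)^C)$. Finally, on a fixed compact subset $Q$ of $\cS_k$,
(\ref{lower}) gives $G\geqslant cR^{-1/2}\Theta_1^\eta$ for large $R$. Thus
$$\int_{Q\cap\cS'}\Theta_1^\eta K_\cL\,\rmd\mu\lesssim R^{-1/2}(\log R)^C.$$
Letting $R\to\infty$, we get $K_\cL=0$ almost everywhere on $\cS'$. \qed

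\section{Application to minimal disks bounded by a polygon}

\subsection{Geometric configuration}

Let $\Gamma\subset\R^3$ be a simple closed polygon with vertices $P_1,\dots,P_n$, indexed modulo
$n$. Let $D_j$ be the line through $P_j$ and $P_{j+1}$. We may assume that consecutive lines are
distinct. Set $\Sigma=\{\im z>0\}$ and $\bar\R=\R\cup\{\infty\}$.

\begin{defn}
A minimal disk bounded by $\Gamma$ is a continuous map $x:\Sigma\cup\bar\R\to\R^3$ that is
harmonic and weakly conformal in $\Sigma$ and maps $\bar\R$ homeomorphically onto $\Gamma$. Two
disks are identified if they differ by a conformal or anticonformal change of parameter.
\end{defn}

If $\Gamma$ is planar, the only disk is the Riemann map. From now on $\Gamma$ is not planar, so
$n\geqslant4$. We normalize the disks so that the preimages $t_j$ of the $P_j$ form a point of
$$M_\R=\{t\in M\,|\,0=t_1<1=t_2<t_3<\dots<t_{n-1}<t_n=\infty\}.$$

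For $t\in M_\R$, the reflections in the intervals $(t_j,t_{j+1})$ generate a group $\hat\pi$ acting
on the universal cover of the punctured sphere, and $\pi$ has index two in it. The group $\hat\pi$
acts on $\R^3$ by the half-turns about the lines $D_j$. The loop around $t_j$ acts by a nontrivial
rotation, whose axis passes through $P_j$ and is normal to $D_{j-1}$ and $D_j$. These axes are not
all parallel, since $\Gamma$ is not planar. So the linear action of $\pi$ fixes no nonzero vector,
and it lifts to an irreducible representation $\rho$ in $\mathrm{SU}_2$.

The translation part of the action defines a class $v_\Gamma\in H$. A reflection induces an
involution $\iota$ of $H$ that fixes $v_\Gamma$. Since it reverses the orientation, it changes the
sign of $\Omega$ and anticommutes with $\star$. Hence $W=\ker(\iota+1)$ is Lagrangian. A real
Lagrangian subspace is transverse to $H^{1,0}$. So for $t$ in a neighbourhood of $M_\R$ in $M$ there
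is a unique holomorphic form $\varphi_t$ with
$$[\varphi_t]\in v_\Gamma+W_\C,$$
and it depends holomorphically on $t$.

For real $t$, the form $\re\varphi_t$ is the harmonic representative of $v_\Gamma$, and
$[\im\varphi_t]=\star v_\Gamma\in W$. There is a unique primitive $x_t$ of $\re\varphi_t$ that is
equivariant for the affine action of $\pi$. By uniqueness it is equivariant for $\hat\pi$. Thus $x_t$
maps $(t_j,t_{j+1})$ into $D_j$, its normal derivative there is orthogonal to $D_j$, and
$x_t(t_j)=P_j$. This is the map of Marx and Shiffman.

Let $X_t$ be a primitive of $\varphi_t$ with $\re X_t=x_t$. We fix its imaginary constant by choosing
cocycles that represent the classes of $H$ linearly. Then the periods of $X_t$ depend only on
$[\varphi_t]$. Set
$$\cC=\{t\in M_\R\,|\,\varphi_t\text{ is null}\}.$$
This is a closed real analytic subset of $M_\R$.

\begin{lemma} \label{compact}
Every minimal disk bounded by $\Gamma$ is $x_t$ for some $t\in\cC$, and these points $t$ lie in a
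compact subset of $M_\R$.
\end{lemma}

\begin{proof}
By Schwarz reflection \cite{dhs}, a disk $x$ extends to a $\hat\pi$-equivariant harmonic map. Near
$t_j$, the map $x-P_j$ is a bounded harmonic section of a flat orthogonal bundle, so $\rmd x$ is
square integrable. Hence $x=x_t$, and conformality means that $\varphi_t$ is null. The isoperimetric
inequality bounds the energy in terms of the length of $\Gamma$. By the Courant--Lebesgue lemma
\cite{dhs}, the normalized boundary maps are equicontinuous. So the $t_j$ stay apart.
\end{proof}

\subsection{The periods of the conjugate surface}

\begin{prop} \label{constantperiods}
The class $[\varphi_t]$ is constant along every real analytic arc in $\cC$.
\end{prop}

\begin{proof}
Extend the arc to a holomorphic curve $w\mapsto t(w)$. The forms $\varphi_{t(w)}$ are null. The
derivative $v$ of their class lies in $W_\C$, and it lies in $\rmi W$ for real $w$. Assume that $v$ is
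not identically zero.

Choose a Fuchsian system at a point of the arc, as in section \ref{fuchs}, and deform it by the
Schlesinger equations. This lifts a germ of the curve to the algebraic variety of quadruples
$(t,A,\Psi,g)$. Here $\Psi$ corresponds to $\varphi_t$, and $g$ is an isomorphism from the fixed space
$H_\C$ to the fibre of the bundle $H_\C$ at $(t,A)$. Along the curve we take for $g$ the flat
identification. On the Zariski closure of the lifted germ, $\Psi$ is null, it satisfies the conditions
of section \ref{fuchs}, and
\begin{equation} \label{affine}
g^{-1}[\Psi]\in v_\Gamma+W_\C.
\end{equation}

The Zariski closure is irreducible. Let $S$ be a smooth affine open subset of it on which the monodromy
has constant rank. We also require that the form $\Xi=g^{-1}\nabla g$, restricted to the leaves, has
constant rank. The germ meets the complement of $S$ in a discrete set. So we can choose a real $w$ with
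$v(w)\neq0$ whose lift $s_0$ lies in $S$. Let $\xi$ be the tangent vector to the curve at $s_0$.

We now argue as in \cite{bcfn}. On a leaf, $g$ is locally a holomorphic map of constant rank to
$\mathrm{GL}(H_\C)$, and the image of $\Xi$ is the tangent space to its image, translated to the identity.
The curve lies in a fibre of $g$, so this subspace is constant along the curve. It depends algebraically on
the point of $S$, and the curve is Zariski dense. Hence it is a constant subspace $\fg$. A submanifold whose
translated tangent spaces all equal $\fg$ forces $\fg$ to be a Lie algebra. So, along each leaf, $g$ stays
locally in a coset of the connected group with Lie algebra $\fg$.

Let $\bar\fg$ be the Lie algebra of the Zariski closure of this group. By Chevalley's theorems
\cite[5.1 and 7.9]{borel}, this closure is the stabilizer of a line $\cL_0$ in a tensor representation, and
$[\bar\fg,\bar\fg]\subset\fg$. The line bundle $g\cL_0$ is parallel along the leaves. Theorem \ref{fixedpart},
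applied at $s_0$, shows that $\theta(\xi)$ and $\theta(\xi)^*$ belong to $\bar\fg$.

The Lie algebra generated by these two operators is stable under adjoints. It is therefore the orthogonal sum
of its centre and its derived algebra. Since $\theta(\xi)$ is nilpotent, its product with any commuting operator
has trace zero, so it is orthogonal to the centre. Hence $\theta(\xi)\in[\bar\fg,\bar\fg]\subset\fg$.

So there is a vector $\xi'$, tangent to the leaf at $s_0$, with $\Xi(\xi')=\theta(\xi)$. Differentiating
(\ref{affine}) in this direction gives
$$\nabla_{\xi'}[\Psi]-\theta(\xi)[\Psi]\in W_\C.$$
The vector $v=\nabla_\xi[\Psi]$ is $\Omega$-orthogonal to $W_\C$, which is Lagrangian and contains $v$. It is
also orthogonal to $\nabla_{\xi'}[\Psi]$, by lemma \ref{isotropy}. Since $\theta(\xi)[\Psi]=v^{0,1}$, we get
$\Omega(v^{1,0},v^{0,1})=0$. But $v$ is purely imaginary, so $v^{0,1}=-\overline{v^{1,0}}$ and
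$\|v^{1,0}\|=0$. Thus $v=0$, a contradiction.
\end{proof}

\begin{lemma} \label{tangential}
Along a real analytic arc in $\cC$, the current of integration over the closed curve $X_t(\bar\R)\subset\C^3$
is constant.
\end{lemma}

\begin{proof}
Write $X=X_t$. Let a dot denote the derivative along the arc at fixed $z$, and a prime the derivative in $z$. By
proposition \ref{constantperiods}, the periods of $X$ are constant. So $\dot X$ is equivariant for the linear
action, and $\dot X\cdot\rmd X$ is a single-valued holomorphic $1$-form on the punctured sphere.

Near $t_j$ the map $\dot X+\dot t_jX'$ is bounded (with $\dot t_n=0$), and $X'\cdot X'=0$. Hence this $1$-form is
$\rmO(|\varphi_t|)$, which grows more slowly than a simple pole. It extends holomorphically to the sphere, and so
it vanishes. Thus $\dot X\cdot X'=0$. Differentiating, and using that $2\dot X'\cdot X'$ is the derivative of
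$X'\cdot X'$ along the arc, we get $\dot X\cdot X''=0$.

The vectors $X'$ and $X''$ are generically independent. Otherwise $X'$ would stay on a null line, and $x_t$, whose
image contains the vertices of $\Gamma$, would be planar. The orthogonal of the plane they span is $\C X'$. So
$\dot X=fX'$ with $f$ meromorphic. On $(t_j,t_{j+1})$, the vectors $\re\dot X$ and $\re X'$ are parallel to $D_j$,
while $\im X'$ is orthogonal to $D_j$ and nonzero except at isolated points. Hence $f$ is real there.

The homotopy of closed curves $X_t(\bar\R)$ therefore has rank at most one. Parametrize each interval
$(t_j,t_{j+1})$ by a fixed interval, using M\"obius maps. By the expansions at the $t_j$, the derivative along the
arc is then bounded and the derivative along the curve is uniformly integrable. The lemma follows from Stokes'
formula.
\end{proof}

\subsection{Finiteness}

We use the following result of Alexander \cite{alexander} and Lawrence \cite{lawrence}. Let $\gamma\subset\C^3$ be a
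rectifiable Jordan curve that is not equal to its polynomial hull $\hat\gamma$. Then $V=\hat\gamma\setminus\gamma$ is
an irreducible analytic curve of finite area in $\C^3\setminus\gamma$, and $\partial[V]=\pm[\gamma]$ as currents.

\begin{lemma} \label{samecurve}
If $x_t$ and $x_{t'}$ are minimal disks bounded by $\Gamma$ and $X_t(\bar\R)=X_{t'}(\bar\R)$, then $t=t'$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the common curve. It is rectifiable, and it is a Jordan curve because its real part is. By the maximum
principle, $X_t$ maps $\Sigma$ into $\hat\gamma$. Set $E=\Sigma\cap X_t^{-1}(\gamma)$, which has measure zero. The map
$X_t:\Sigma\setminus E\to V$ is proper. Comparing $\partial(X_t)_*[\Sigma]=[\gamma]$ with $\partial[V]=\pm[\gamma]$
shows that it has degree one.

We claim that $E$ is countable. Otherwise $E$ has a nonisolated point $z$ with $X_t'(z)\neq0$ and $X_t(z)=X_t(z_0)$,
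where $z_0$ lies in some interval $(t_j,t_{j+1})$ and $X_t'(z_0)\neq0$. The germs of complex curves defined by $X_t$ at
$z$ and at $z_0$ have a nonisolated intersection, so they coincide. This contradicts the fact that the degree is one.

The same holds for $X_{t'}$. Hence $X_{t'}^{-1}\circ X_t$ is a biholomorphism between the complements in $\Sigma$ of two
closed countable sets. Such sets are removable for maps to $\Sigma$, so it extends to an automorphism of $\Sigma$. This
automorphism fixes $0$, $1$ and $\infty$. It is the identity, and $t=t'$.
\end{proof}

\begin{thm} \label{finite}
Every simple closed polygon in $\R^3$ bounds only finitely many minimal disks.
\end{thm}

\begin{proof}
We may assume that the polygon is not planar. Two points in the same connected component of the real analytic set $\cC$
are joined by finitely many real analytic arcs. By lemmas \ref{tangential} and \ref{samecurve}, each component therefore
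contains at most one point $t$ for which $x_t$ is a minimal disk bounded by $\Gamma$. By lemma \ref{compact}, these points
lie in a compact subset of $M_\R$, and a compact set meets only finitely many components of $\cC$.
\end{proof}

\begin{rem}
The proof gives no explicit bound on the number of disks. It uses that $\varphi_t$ is square integrable, so it does not
cover the disks with helicoidal ends studied in \cite{daniel}.
\end{rem}

\end{document}
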